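# Loop products and Berger's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose every geodesic of a simply connected manifold closes up after unit time. At the marked point of any loop we can then attach a closed geodesic, in any direction, and this moves the Morse theory of the loop space up by one period. We use this operation to show that all prime geodesics have the same length, provided the manifold has dimension three or has non-zero second Betti number. This proves Berger's conjecture for the three-sphere and for all complex projective spaces.

## 1. Introduction

A Riemannian manifold is called *Besse* if all its geodesics are closed, and *Zoll* if moreover its prime closed geodesics all have the same length. Berger conjectured that every simply connected Besse manifold is Zoll. We prove two cases.

**Theorem 4.4.** *A simply connected Besse manifold of dimension three is Zoll.*

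**Theorem 7.5.** *A simply connected Besse manifold with $H^2(M;\mathbb Q)\neq0$ is Zoll. In particular, every Besse metric on $\mathbb CP^m$ is Zoll.*

Both come from the loop product $\bullet$ of Chas and Sullivan [CS], which intersects the marked points of two families of loops and composes the loops there. Normalize the period of the geodesic flow to be $1$. Let $\Lambda$ be the free loop space and $\Lambda^t$ the set of loops of energy at most $t^2$. For each positive integer $N$, the geodesics of length $N$ and the directions in which they can be shortened form a cycle $\Theta$ in $\Lambda^N$.

**Theorem 3.3.** *The loop product with $\Theta$ is an isomorphism from $H_*(\Lambda,M)$ to $H_*(\Lambda,\Lambda^N)$.*

Now suppose some geodesics close early. In dimension three they form a lens space. The torsion in its homology would have to be cancelled at the next critical level, but the cell that should cancel it is a loop product of two cycles.

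When $H^2(M;\mathbb Q)\ne0$, the loop space has an infinite cyclic cover, containing one copy of the constant loops for each integer. Localization at these copies turns an equivariant homology class into a rational function with poles at the integers. Theorem 3.3 forces the function of $\Theta$ to have no zeros. Write $\dim M=2m$ and $\deg\Theta=2m(k+1)$.

**Theorem 6.3.** *Up to a unit, the rational function of $\Theta$ is*
$$k!\,\prod_{s=1}^{m+1}\ \prod_{j=\alpha_s}^{\beta_s}\frac1{y-j},$$
*where the $[\alpha_s,\beta_s]$ are concentric intervals with integer endpoints and average length $k$.*

For a suitable large prime $p$, the $p$-th iterates of the shortest geodesics are visible in the pairs of poles at distance $p$. These geodesics then have the cohomology of a product $\mathbb CP^{a-1}\times\mathbb CP^{a-1}$, in which reversal exchanges the factors. By the Lefschetz formula some geodesic is its own reverse, which is absurd.

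Berger's conjecture was proved for $S^2$ by Gromoll and Grove [GG], and for topological spheres of dimension at least four by Radeschi and Wilking [RW]. As far as we know, these have remained the only known cases. Combining them with ours we obtain

**Corollary 7.6.** *Berger's conjecture holds for every manifold which does not have the cohomology ring of $\mathbb HP^m$, $m\ge2$, or of the Cayley plane. In particular it holds in dimensions at most $7$, and in all dimensions not divisible by $4$.*

We do not settle the quaternionic and Cayley cases (see Remark 8.3).

Several of our ideas have earlier sources. The filtered loop product, and the class $\Theta$ for Zoll metrics, are due to Goresky and Hingston [GH]; see [COS] for recent work on these products for rank one symmetric spaces. A periodicity of the same kind in symplectic homology is due to Uebele [U2]. Section 4 depends on the perfectness theorem of [RW], and index formulas like (2.1) and the use of cyclic subgroups of the circle also appear there. Treating the equivariant homology of a covering of the loop space as a module over difference operators is an idea of Givental [Gi].

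**Table of contents**

1. Introduction.
2. The critical manifolds $C_t$ and their indices.
3. The loop product of two critical manifolds, and the class $\Theta$.
4. The case of $S^3$.
5. Capped loops, the operators $q$ and $y$, and the module generated by $\Theta$.
6. The rational function $R$ of $\Theta$.
7. The poles of $R$ modulo a prime, and the case of $\mathbb CP^m$.
8. Examples.

## 2. The critical manifolds $C_t$

Unless otherwise stated, $M$ is a simply connected Besse manifold of dimension $n\ge3$. By Wadsley's theorem [Wa], the geodesic flow on the unit tangent bundle $UM$ is periodic, and so $M$ is compact. Scale the metric so that the least period is $1$. The flow is then an effective action of $\mathbb R/\mathbb Z$ with finitely many isotropy groups, all finite, and $M$ is Zoll exactly when the action is free. Note that $UM$ is simply connected.

Let $C_t\subset UM$ be the fixed set of the time $t$ map. It is a closed contact submanifold, and it depends only on the order of $t$ in $\mathbb R/\mathbb Z$. If $t$ is not an integer, its components have dimension at most $2n-3$. We call $t>0$ a *level* if $C_t\neq\emptyset$.

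Let $\Lambda$ be the space of $H^1$ loops $\mathbb R/\mathbb Z\to M$. Define $\Lambda^t$ and $\Lambda^{<t}$ by $\int|\dot\gamma|^2\le t^2$ and $\int|\dot\gamma|^2<t^2$. Thus $\Lambda^0=M$. The group $O(2)$ acts by reparametrization, and we write $\tau$ for reversal.

The energy is a Morse–Bott function whose critical set at level $t$ is $C_t$. The null space of the Hessian consists of the periodic Jacobi fields. So, up to equivariant homotopy, $\Lambda^t$ is obtained from $\Lambda^{<t}$ by attaching the negative disc bundle of $C_t$. The *local homology* at level $t$ is
$$H_*(\Lambda^t,\Lambda^{<t})=H_*(\Lambda^t,\Lambda^t\setminus C_t)=\bigoplus_C H_{*-\lambda}(C;o).$$
Here $C$ runs over the components of $C_t$, $\lambda$ is the index of $C$ at level $t$, and $o$ is the orientation system of the negative bundle.

**Remark 2.1.** Iteration embeds $C_t$ in $C_{jt}$. The negative bundle at level $t$ is isomorphic to the $\mathbb Z/j$-fixed part of the restricted negative bundle at level $jt$. For odd $j$ the remaining part is complex, so the two orientation systems agree.

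**Remark 2.2.** No reflection in $O(2)$ has a fixed point on $C_t$, because $\gamma(s-r)=\gamma(r)$ for all $r$ implies $\dot\gamma(s/2)=0$.

Let $s,t$ be levels. Let $C$ be a component of $C_s$ which lies in a component $C'$ of $C_t$. Then $C$ also lies in a component $C''$ of $C_{s+t}$. Denote the three indices by $\lambda,\lambda',\lambda''$.

**Lemma 2.3.** $\ \lambda+\lambda'+\dim C'-n\ \le\ \lambda''\ \le\ \lambda+\lambda'+n-1.$

*Proof.* Fix a vector in $C$. Let $I,I',I''$ be the index forms of the closed geodesics of lengths $s,t,s+t$ with this initial vector. Two fields $X,X'$ along the first two geodesics which agree at the marked point join to a field along the third, on which $I''=I(X)+I'(X')$.

Take a maximal negative subspace for $I''$ consisting of normal fields. The joined fields in it have codimension at most $n-1$, and dimension at most $\lambda+\lambda'$. This gives the right inequality.

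For the left inequality, let $K$ be the space of joined fields $(X,X')$ for which $X$ and $X'$ each lie in the sum of the negative and null spaces. Then
$$\dim K\ge(\lambda+\dim C)+(\lambda'+\dim C')-n,$$
and $I''\le0$ on $K$. Suppose an element of $K$ projects to zero in the negative space of $I''$. Then it is a null vector, hence a smooth Jacobi field, and so it is determined by $X$. Also $I(X)=0$, so $X$ is tangent to $C$. Therefore $\dim K\le\lambda''+\dim C$. ∎

If $t=N$ is an integer, then $C'=UM$, $C''=C$, and the two bounds coincide. Writing $\lambda_N$ for the index at level $N$, we get
$$\lambda''=\lambda+\lambda_N+n-1.\tag{2.1}$$
In particular $\lambda_N+n-1=N(\lambda_1+n-1)$.

## 3. The loop product and the class $\Theta$

Two loops with the same marked point can be composed so that the square roots of their energies add. So the loop product, which has degree $-n$, respects the filtration. It defines maps
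$$H_*(\Lambda^s,\Lambda^{s'})\otimes H_*(\Lambda^t)\longrightarrow H_*(\Lambda^{s+t},\Lambda^{s'+t}),$$
together with absolute and local versions, all compatible with the long exact sequences [GH, §5].

When two closed geodesics are composed, the result has a corner and can be shortened, unless their initial vectors agree. So the local product only sees the diagonal. Here is the precise statement.

**Lemma 3.1.** *Suppose the left inequality of Lemma 2.3 is an equality, and the negative bundle of $C'$ is oriented. Then the negative bundles of $C$ and $C''$ have isomorphic orientation systems over $C$. The local product with the fundamental class of $C'$ is, up to sign, the map $H_*(C;o)\to H_*(C'';o)$ induced by inclusion.*

*Proof.* Let $D,D'\subset\Lambda$ be small negative disc bundles of $C,C'$. Let $Z\subset D\times D'$ be the set of pairs with equal marked points. We may compose loops at the fixed time $s/(s+t)$, since the energy of the composite is convex in this time. Composition maps $Z$ to $\Lambda^{s+t}$, and the preimage of $C_{s+t}$ is the diagonal copy of $C$. By excision, only a neighbourhood of this diagonal matters.

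Under our hypothesis both estimates for $\dim K$ in Lemma 2.3 are equalities. The first says that the two evaluation maps are transversal along the diagonal. Thus $Z$ is a manifold there, with tangent space $K$. The second says that the normal bundle of $C$ in $Z$ projects isomorphically to the negative bundle $E''$ of $C''$, restricted to $C$. Since $M$, $C$ and $D'$ are oriented, this identifies the orientation systems.

A local class on $C$ has the form $\zeta\cap[D]$ with $\zeta\in H^*(C;o)$. By transversality, its product with $[D']$ is the image of $\zeta\cap[Z]\in H_*(Z,Z\setminus C)$. In Morse–Bott coordinates, the local homology of $C''$ is computed by projecting to $(E'',E''\setminus C'')$. Near $C$, the resulting map from $(Z,Z\setminus C)$ is homotopic to its normal derivative. This derivative is a bundle isomorphism covering $C\subset C''$, and the lemma follows from the Thom isomorphism. ∎

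Fix a positive integer $N$, and put $\delta=\lambda_N+2n-1$. The negative bundle of $C_N=UM$ is orientable, and its total space has dimension $\delta$.

All earlier cells have dimension at most $\delta-2$. Indeed, let $C$ be a component of index $\lambda$ at a level $t<N$. Since $C_{N-t}=C_t$, Lemma 2.3 gives $\lambda+\dim C\le\lambda_N+n\le\delta-2$. Also $\dim M\le\delta-2$. Hence
$$H_\delta(\Lambda^N)\cong H_\delta(\Lambda^N,\Lambda^{<N}).\tag{3.1}$$

**Definition 3.2.** $\Theta\in H_\delta(\Lambda^N)$ is the class which corresponds under (3.1) to the fundamental class of $UM$.

By (2.1) and Lemma 3.1, the product with $\Theta$ maps the local homology at each level $s$ isomorphically to that at level $s+N$. Every level above $N$ has this form. By the five lemma and passage to the limit, we have

**Theorem 3.3.** *The loop product with $\Theta$ is an isomorphism from $H_*(\Lambda,M)$ to $H_{*+\delta-n}(\Lambda,\Lambda^N)$.*

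## 4. The three-sphere

We use the following results of Radeschi and Wilking in this section only.

**Theorem 4.1** ([RW]). *For a simply connected Besse manifold, the energy is perfect for $H^*_{S^1}(\Lambda,M;\mathbb Q)$: the Poincaré series of this group is the sum of those of the groups $H^*_{S^1}(\Lambda^t,\Lambda^{<t};\mathbb Q)$. If $M$ is spin, all negative bundles are orientable.*

Let $n=3$, so that $M$ is a homotopy sphere and $UM\cong M\times S^2$. Suppose that $M$ is not Zoll. Let $X$ be the quotient of $UM$ by the flow. It is a symplectic orbifold, and by the Gysin sequence its Poincaré polynomial is $(1+z^2)^2$.

**Lemma 4.2.** *The points of $UM$ with non-trivial isotropy form disjoint connected three-manifolds $C^1,\dots,C^r$. All orbits in $C^i$ have the same period $1/w_i$, and $C^i$ is a circle bundle over a two-sphere $S_i\subset X$ with Euler number $e_i\ge2$.*

*List the index $\lambda$ for each three-dimensional critical component, at every level, and list $\lambda_N$ and $\lambda_N+2$ for each integer level. Then the list is $2,4,6,\dots$, without repetitions.*

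*Proof.* By homotopy invariance, the Poincaré series of $H^*_{S^1}(\Lambda,M;\mathbb Q)$ can be computed from the round metric. It is
$$z^2+2z^4+2z^6+\cdots=(1+z^2)(z^2+z^4+z^6+\cdots).$$
By Theorem 4.1, a critical component $C$ contributes $z^\lambda$ times the Poincaré polynomial of $C/S^1$. So all indices are even and positive. A three-dimensional component has quotient a sphere, and contributes $z^\lambda(1+z^2)$. An integer level contributes $(z^{\lambda}+z^{\lambda+2})(1+z^2)$. By Remark 2.2, circles occur in pairs, and each pair contributes $2z^\lambda$.

Suppose there are circles, and let $\lambda$ be their least index. Then $\lambda>2$. Comparing coefficients inductively, each of $2,\dots,\lambda-2$ is listed exactly once. Then the coefficient of $z^\lambda$ is at least $1+2$, which is false. So there are no circles, and the assertion about the list follows.

Every fixed component of a non-trivial subgroup is therefore three-dimensional. Two such components which meet are equal, since their intersection is a union of such components. This gives the $C^i$ and the $w_i$.

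The Euler number $e_i$ is positive because $S_i$ is symplectic. Since the list has no repetitions, $\tau$ preserves $C^i$. So $O(2)$ acts freely on $C^i$ at level $1/w_i$. By Smith theory, $(\mathbb Z/2)^2$ cannot act freely on a mod $2$ homology sphere. Hence $e_i$ is even. ∎

**Lemma 4.3.** $r=1$.

*Proof.* Put $2c=\lambda_1+2$. By (2.1), adding one period raises each entry of the list by $2c$. So each period supplies $c$ entries, that is,
$$c=2+\sum_i(w_i-1).$$

The contact distribution of $UM$ is the complexification of an oriented plane bundle, so its determinant is trivial. In this trivialization, the winding number of the linearized flow over one period is half the mean index [Lo], which is $c$. Thus the orbifold Chern class of $X$ is $c$ times the symplectic class. The area of $S_i$ is $e_i/w_i$. So the normal bundle of $S_i$ has orbifold degree
$$c\,e_i/w_i-2.$$
If $r\ge2$, then $c>w_i$ for each $i$, and these degrees are positive. Then $S_1$ and $S_2$ are disjoint and have positive self-intersection. Since $b_2(X)=2$, the signature of $X$ is $2$.

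On the other hand, the isotropy groups act by rotations about the $S_i$, so the space underlying $X$ is a manifold. The involution $\tau$ acts freely on it. It reverses the symplectic form, and so preserves the orientation. The quotient has $b_1=0$ and Euler characteristic $2$, hence $b_2=0$. Its double cover $X$ therefore has signature $0$, a contradiction. ∎

**Theorem 4.4.** *A simply connected Besse manifold of dimension three is Zoll.*

*Proof.* Suppose not. Write $C,w,e$ for $C^1,w_1,e_1$, and use integer coefficients. The levels are the numbers $j/w$. By Lemma 2.3 their indices do not decrease with $j$. So by Lemma 4.2 the first two indices are $2$ and $4$, and all others are at least $6$.

At the first level, $H_*(\Lambda^{1/w},M)=H_{*-2}(C)$. This is $\mathbb Z$ in degrees $2$ and $5$, and $\mathbb Z/e$ in degree $3$. Since $H_1(M)=H_4(M)=0$, the point class and the fundamental class of $C$ lift to classes $\xi\in H_2(\Lambda^{1/w})$ and $\eta\in H_5(\Lambda^{1/w})$.

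Lemma 3.1 applies with $C'=C$, because $2+2+3-3=4$. It shows that $\xi\bullet\eta\in H_4(\Lambda^{2/w})$ maps to a generator of $H_4(\Lambda^{2/w},\Lambda^{1/w})=\mathbb Z$. Hence the boundary map
$$H_4(\Lambda^{2/w},\Lambda^{1/w})\longrightarrow H_3(\Lambda^{1/w},M)$$
is zero, and $H_3(\Lambda,M)=\mathbb Z/e\neq0$. But $\Lambda\simeq S^3\times\Omega S^3$, so $H_3(\Lambda,M)=0$. ∎

## 5. Capped loops and the operators $q$ and $y$

By the Bott–Samelson theorem, a simply connected Besse manifold has the integral cohomology ring of a compact rank one symmetric space (see [Be, Chapter 7] and [FLS]). From now on suppose $H^2(M;\mathbb Q)\ne0$. Then $n=2m$ with $m\ge2$, and
$$H^*(M)=\Bbbk[x]/x^{m+1},$$
where $x$ generates $H^2(M;\mathbb Z)$. The coefficient ring $\Bbbk$ is $\mathbb Z$ with finitely many primes inverted. We will enlarge this set of primes twice, independently of $N$.

Informally, we now give each loop a capping disc, and remember only the integral of $x$ over the disc. Precisely, let $P\to M$ be the circle bundle with class $x$. It is a homotopy sphere of dimension $2m+1$. Let $\widetilde\Lambda$ be the quotient of the loop space of $P$ by the group of null-homotopic loops in $U(1)$. It is an infinite cyclic cover of $\Lambda$. Write $q$ for the generating deck transformation and $\widetilde\Lambda^t$ for the preimage of $\Lambda^t$. Then $\widetilde\Lambda^0$ consists of copies $M_j=q^jM_0$ of $M$, where $j$ is the winding number in the fibre of $P$.

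The group $O(2)$ acts on $\widetilde\Lambda$. Rotations commute with $q$, and $\tau M_j=M_{-j}$. The character $e^{if}\mapsto e^{i\int f}$ of the group of null-homotopic loops defines an $O(2)$-equivariant line bundle on $\widetilde\Lambda$. This bundle is compatible with iteration of loops. Let $y\in H^2_{S^1}(\widetilde\Lambda)$ be its Chern class, and let $u$ generate $H^2(BS^1)$. Non-equivariantly, $y$ is the pullback of $x$ by evaluation at the marked point. With a suitable sign for $u$,
$$y|_{M_j}=x+ju,\qquad q^*y=y+u,\qquad\tau^*y=y,\qquad\tau^*u=-u.$$

The cover is trivial over each critical component. Indeed, some iterate of the component lies in the simply connected $UM$. So the class of the cover in $H^1(C;\mathbb Z)$ is torsion, hence zero.

Loops in $\widetilde\Lambda$ can be composed, and Section 3 applies sheet by sheet. Choosing a sheet over $C_N$, we obtain a generator $\Theta$ of the free $\Bbbk[q^{\pm1}]$-module $H_\delta(\widetilde\Lambda^N)$. Theorem 3.3 holds for it, and the product with $\Theta$ sends $x^i\cap[M_j]$ to $q^j(x^i\cap\Theta)$.

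**Lemma 5.1.** *We have $\delta=2m(k+1)$, where $k$ is a positive integer proportional to $N$. The group $H_*(\widetilde\Lambda^N)$ is torsion-free and concentrated in even degrees. There is an exact sequence*
$$0\longrightarrow H_*(\widetilde\Lambda^0)\xrightarrow{\ \bullet\Theta\ }H_{*+2mk}(\widetilde\Lambda^N)\longrightarrow G_{*+2mk}\longrightarrow0,$$
*where $G$ is finitely generated over $\Bbbk$ and vanishes above degree $\delta-2m$. The operator $1-q$ is nilpotent on $G$, and zero on $G_{\delta-2m}$.*

*Proof.* The space $\widetilde\Lambda$ fibres over $M$ with fibre homotopy equivalent to $\Omega P$, and $H_*(\Omega P)=\Bbbk[\theta]$ with $|\theta|=2m$. The Serre spectral sequence is multiplicative for the loop product [CJY, GS], and it collapses by parity. So, with degrees lowered by $n$, the associated graded ring of $H_*(\widetilde\Lambda)$ is
$$\Bbbk[x,\theta]/x^{m+1},\qquad|x|=-2.$$
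The operator $q$ acts trivially on this ring, because $\Omega P$ is connected.

By Theorem 3.3, the square formed by the two maps
$$H_*(\widetilde\Lambda^0)\xrightarrow{\bullet\Theta}H_*(\widetilde\Lambda^N),\qquad H_*(\widetilde\Lambda)\xrightarrow{\bullet\Theta}H_*(\widetilde\Lambda)$$
and the inclusions has a Mayer–Vietoris sequence. In particular the second map is an isomorphism in high degrees. So $\Theta$ is not nilpotent over any residue field of $\Bbbk$. Its leading term must then be a unit times some $\theta^k$. Thus $\delta-n=2mk$, which is proportional to $N$ by (2.1).

It follows that the second map is injective. Its cokernel $G$ has a basis with leading terms $x^i\theta^j$, $j<k$. This gives the stated properties of $G$.

By parity the Mayer–Vietoris sequence breaks into short exact sequences
$$0\to H_*(\widetilde\Lambda^0)\to H_*(\widetilde\Lambda)\oplus H_{*+2mk}(\widetilde\Lambda^N)\to H_{*+2mk}(\widetilde\Lambda)\to0.$$
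So $H_*(\widetilde\Lambda^N)$ is even and torsion-free, and the two maps have the same kernel and cokernel. ∎

Now we bring in the rotation of loops. For a finite-dimensional $S^1$-complex, let $\mathcal H_*$ be the equivariant homology theory associated with Borel cohomology [Jo, AFP]. It is computed by the complex $C_*[u]$ with differential $\partial+u\Delta$, where $\Delta$ is the rotation operator and $u$ has degree $-2$. We use the following standard properties.

* $\mathcal H_*$ is a module over $H^*_{S^1}$, and $\mathcal H_*(\mathrm{point})=\Bbbk[u]$ vanishes in positive degrees.
* There is a long exact sequence $\cdots\to\mathcal H_{*+2}\xrightarrow{u}\mathcal H_*\to H_*\to\cdots$.
* The Thom isomorphism and Poincaré duality identify the local group of a critical component $C$ with $H^*_{S^1}(C;o)$.

Put $V=\mathcal H_*(\widetilde\Lambda^N)$. It vanishes above degree $\delta$. By Lemma 5.1 and descending induction, $V$ is concentrated in even degrees, has no $u$-torsion and no $\mathbb Z$-torsion, and $V/uV=H_*(\widetilde\Lambda^N)$. So $\Theta$ lifts uniquely to $V$, and $\tau\Theta=\pm q^j\Theta$ for some $j$.

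Let $V'\subset V$ be the span of $\Theta,y\Theta,\dots,y^m\Theta$ over $\Bbbk[q^{\pm1},u]$.

**Corollary 5.2.** *Some power of $1-q$ maps $V$ into $V'$. Moreover $(1-q)y^{m+1}\Theta\in V'$.*

*Proof.* The module $V/V'$ is bounded above, and its reduction modulo $u$ is $G$. So it is finitely generated over $\Bbbk[u]$, and each of its homogeneous parts has a finite filtration by quotients of homogeneous parts of $G$. This proves the first assertion. It also shows that $1-q$ kills $V/V'$ in degree $\delta-2m$. Since $x^{m+1}=0$, the class $y^{m+1}\Theta$ is $u$ times an element of $V$ of that degree. ∎

## 6. The rational function $R$

Let $\mathcal R$ be the space of rational functions in $y$ over $\mathbb Q$, modulo polynomials, whose poles are at integers and have order at most $m+1$. We always take the representative which vanishes at infinity. Let $y$ act by multiplication, and let $(qf)(y)=f(y-1)$.

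Set $u=1$, and put
$$L^0=\mathcal H_*(\widetilde\Lambda^0)/(u-1),\qquad L=V/(u-1)V.$$
Identify $x^i\cap[M_j]$ with $(y-j)^{i-m-1}$. Then $L^0$ becomes the subgroup of $\mathcal R$ whose principal parts have coefficients in $\Bbbk$. This identification respects $q$ and $y$. The push-forward to a point, written $\int$, becomes the sum of the residues.

Setting $u=1$ is exact on graded modules and kills $u$-torsion. Rotation has finite isotropy on each $C_t$, so the local groups are rationally $u$-torsion. Since $L$ is torsion-free, we obtain
$$L^0\subset L\subset\mathcal R.$$
Let $R\in L$ be the function corresponding to $\Theta$. We determine first its behaviour at infinity, and then its poles.

**Lemma 6.1.** *After inverting finitely many primes, independent of $N$, the leading term of $R$ at infinity is a unit of $\Bbbk$ times $k!\,y^{-(k+1)(m+1)}$.*

*Proof.* Since $x^{m+1}=0$, we have $y^{m+1}=ug$ with $g\in H^{2m}_{S^1}(\widetilde\Lambda)$. If $g$ vanished on the fibre $\Omega P$, it would be a form of degree $m$ in $u$ and $y$. Restricting to a point of $M_j$ would then give $j^{m+1}=g(1,j)$ for every $j$, which is impossible. So $\langle g,\theta\rangle\ne0$, and we make this number a unit. As $\theta$ is primitive, $\langle g^k,\theta^k\rangle$ is a unit times $k!$.

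The coefficient of $y^{-e-1}$ in the expansion of $R$ at infinity is $\int y^e\Theta$. Write $e=j(m+1)+i$ with $0\le i\le m$. Then
$$\int y^e\Theta=u^j\int g^jy^i\Theta.$$
If $e<k(m+1)+m$, the class $g^jy^i\Theta$ has positive degree, so its push-forward is zero. For $j=k$ and $i=m$ we get $\langle g^k,x^m\cap\Theta\rangle$. This is a unit times $k!$, since $x^m\cap\Theta$ is a unit times the image of $\theta^k$. ∎

By Corollary 5.2, a power of $1-q$ takes $y^{-m-1}$ into the span of the $q^jy^iR$. So $R$ has a pole of order $m+1$. For $1\le s\le m+1$, let $\alpha_s$ and $\beta_s$ be the least and the greatest integer at which $R$ has a pole of order at least $s$. The intervals $[\alpha_s,\beta_s]$ decrease with $s$. Put
$$A(y)=\prod_s(y-\alpha_s),\qquad B(y)=\prod_s(y-\beta_s).$$

**Lemma 6.2.** $\ A(y)R(y)=B(y-1)R(y-1)$.

*Proof.* The second assertion of Corollary 5.2 gives a finite relation
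$$\sum_jq^j(A_jR)=0\quad\text{in }\mathcal R,$$
where $A_0$ and $-A_1$ are monic polynomials of degree $m+1$, and the other $A_j$ have degree at most $m$.

Let $h$ be the greatest index with $A_h\ne0$. At the point $\beta_s+h$, the terms with $j<h$ have poles of order less than $s$. So $A_hR$ has a pole of order less than $s$ at $\beta_s$.

For a given $\beta$ among the $\beta_s$, the indices $s$ with $\beta_s=\beta$ form an interval which ends at the order of the pole of $R$ at $\beta$. Hence $A_h$ vanishes at $\beta$ at least as many times as there are such indices. Thus $B$ divides $A_h$. This forces $h=1$ and $A_1=-B$. In the same way, the least index is $0$, and $A_0=A$.

So the two sides of the asserted equation differ by a polynomial. Both vanish at infinity by Lemma 6.1, since $k\ge1$. ∎

**Theorem 6.3.** *Up to a unit of $\Bbbk$,*
$$R=k!\,\prod_{s=1}^{m+1}\ \prod_{j=\alpha_s}^{\beta_s}\frac1{y-j}.$$
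*The intervals $[\alpha_s,\beta_s]$ are concentric, and $\sum_s(\beta_s-\alpha_s)=(m+1)k$.*

*Proof.* The double product satisfies the equation of Lemma 6.2. The quotient of $R$ by it is a periodic rational function, hence a constant. Lemma 6.1 determines the constant and the number of factors. Finally, $\tau$ takes $R(y)$ to $\pm R(-y)$, and $\tau\Theta=\pm q^j\Theta$. So the orders of the poles are symmetric about a point. ∎

We call $W=\beta_1-\alpha_1$ the *width* of $R$.

## 7. The poles of $R$ modulo a prime

Suppose that $M$ is not Zoll. We will compute $L/L^0$ at a large prime in two ways, once from the geodesics and once from $R$.

Let $t_1$ be the least level whose rational local homology in $\Lambda$ is non-zero, and let $t_2$ be the next level after $t_1$.

**Lemma 7.1.** $t_1<1$.

*Proof.* Suppose not. We have $H_1(\Lambda,M;\mathbb Q)\ne0$, and by (2.1) the levels above $1$ have index at least $n-1$. Hence $\lambda_1\le1$. So the negative bundle at level $1$ is trivial of rank at most one. Take a level $1/w<1$. By Remark 2.1 its negative bundle is orientable. Its rational local homology is then non-zero, a contradiction. ∎

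Put $J=H^*_{S^1}(C_{t_1};o)$, and write $v$ instead of $u$ for the equivariant parameter acting on $J$. Choosing a sheet over each component of $C_{t_1}$ makes $J$ a graded $\Bbbk[v,y]$-module. Invert finitely many more primes, so that:

* all primes up to $2m$ are units;
* the orders of the isotropy groups of the flow, and of rotation on $C_{t_1}$, are units;
* the local homology vanishes at all levels below $t_1$;
* $J$ is free over $\Bbbk$.

Then $J$ is non-zero, has finite rank, and is self-dual by Poincaré duality. Since $t_1$ is not an integer, $\dim C_{t_1}/S^1\le4m-4$. So $v^{2m-1}J=0$.

Let $p$ be a prime which is not a unit in $\Bbbk$, and localize all coefficients at $p$. Put
$$\mathcal O=\mathbb Z_{(p)}[y],\qquad\mathfrak m=(p,y),\qquad T=L/L^0,\qquad Q=J/(v-p)J.$$
The $\mathcal O$-module $Q$ has length equal to the rank of $J$, and it is killed by a power of $\mathfrak m$. It is isomorphic to its Pontryagin dual, because $v-p$ is self-adjoint on $J$. Also
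$$p^{2m-1}Q=0.\tag{7.1}$$
Write $q^jQ$ for the module $Q$ with the action of $y$ replaced by that of $y+j$.

**Lemma 7.2.** *If $N/p<t_1$, then $T=0$. If $t_1\le N/p<t_2$, then $T\cong\bigoplus_{j\in\mathbb Z}q^jQ$, compatibly with $q$ and $y$.*

*Proof.* Since $L^0\to L$ is injective, $T=\mathcal H_*(\widetilde\Lambda^N,\widetilde\Lambda^0)/(u-1)$. A level $t\le N$ contributes nothing unless rotation on $C_t$ has an isotropy group of order divisible by $p$.

In that case $t/p$ is a level. Moreover $C_t=C_{t/p}$ in $UM$, because $p$ is prime to the isotropy of the flow. The orientation systems agree by Remark 2.1. So the local homology at level $t$ vanishes if $t/p<t_1$. Only the level $pt_1$ can remain.

At that level, take the $p$-th iterates of the chosen sheets. The circle acts on them through its $p$-fold covering. The Borel construction of this action is a circle bundle over $(C_{t_1})_{hS^1}\times BS^1$, with Euler class $v-pu$. Multiplication by this class is injective on $J[u]$, so the equivariant cohomology is $J[u]/(v-pu)$. Setting $u=1$ gives $Q$, and the other sheets give the $q^jQ$. ∎

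Now we turn to $R$. Partial fractions introduce the denominator $p$ only when two poles are congruent modulo $p$. For $1\le a,b\le m+1$, put
$$\rho_{a,b}=\frac1{y^a(y-p)^b}\in\mathcal R/L^0,\qquad Q_{a,b}=\mathcal O\rho_{a,b}\cong\mathcal O/\bigl(y^a,(y-p)^b\bigr).$$
The ring on the right is a complete intersection of length $ab$. So $Q_{a,b}$ has simple socle and is its own Pontryagin dual.

Say that $(a,b)$ *occurs* if, for some $j$, the function $R$ has poles of orders $a$ and $b$ at $j$ and $j+p$. By Theorem 6.3, some pair occurs exactly when $p\le W$, and if $(a,b)$ occurs then so does $(b,a)$.

**Lemma 7.3.** *Suppose $W<2p$. Then $T$ contains $k!\,\rho_{a,b}$ for each pair which occurs. Some power of $1-q$ maps $T$ into the submodule generated by these elements under $y$ and $q^{\pm1}$.*

*Proof.* The finite module $\mathcal OR\subset\mathcal R/L^0$ splits into its primary parts at the ideals $(p,y-j)$. The corresponding component of $R$ is the sum of its principal parts at the poles congruent to $j$. There are at most two such poles. If there is only one, its principal part is integral by Theorem 6.3, and the component is zero. If they are $j$ and $j+p$, the component generates the same $\mathcal O$-module as $k!\,q^j\rho_{a,b}$, because the other factors of $R$ act invertibly. Now apply Corollary 5.2. ∎

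**Proposition 7.4.** *The conditions $t_1\le N/p<t_2$, $\ k<p$ and $W<2p$ cannot all hold.*

*Proof.* Suppose they do. Then $k!$ is a unit. Let $T_0=\bigoplus_iq^{pi}Q$ be the $\mathfrak m$-primary part of $T$.

*Step 1: $Q$ is cyclic.* The elements of $\mathcal R/L^0$ killed by $\mathfrak m$ are spanned by the functions $1/\bigl(p(y-pi)\bigr)$. They form a free module of rank one over $\mathbb F_p[q^{\pm p}]$. The elements of $T_0$ killed by $\mathfrak m$ form a free submodule, whose rank is the dimension of the socle of $Q$. So this socle is simple. By duality, $Q$ is cyclic.

*Step 2: $Q_{a,b}\cong q^{pi}Q$ for some $i$ and some pair which occurs.* We have $T_0/\mathfrak mT_0\cong\mathbb F_p[q^{\pm p}]$, and no power of $1-q^p$ kills this module. By Lemma 7.3, $\rho_{a,b}\notin\mathfrak mT_0$ for some pair which occurs. So one of the projections $Q_{a,b}\to q^{pi}Q$ is surjective. One of them is injective, since $Q_{a,b}$ has simple socle. Hence the lengths are equal, and the surjection is an isomorphism.

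*Step 3: $a=b$.* Suppose $a<b$. The other case is the same, with $y-p$ in place of $y$. Then $y^a$ kills $Q_{a,b}/p$. By duality it kills the elements of order $p$ in $Q_{a,b}$. By Step 2, it kills all elements of order $p$ in $T_0$.

Since $(b,a)$ also occurs, $T_0$ contains $\rho_{a,a+1}$ and $\rho_{a+1,a}$. These generate $\mathfrak mQ_{a+1,a+1}$, which contains every proper submodule of $Q_{a+1,a+1}$. So $T_0$ contains the kernel of $p$ on $Q_{a+1,a+1}$. This kernel is dual to $\mathbb F_p[y]/y^{a+1}$, and so is not killed by $y^a$. This is a contradiction.

*Step 4: the trace of $\tau$.* By Step 1 and Nakayama's lemma, $J$ is a cyclic graded module over $\mathbb Z_{(p)}[v,y]$. In particular it comes from a single component $C$ of $C_{t_1}$, and lies in degrees of one parity.

Sending $v$ to the initial form of $p$ defines a surjection $J/pJ\to\operatorname{gr}_{\mathfrak m}Q$. It is an isomorphism, since the lengths agree. The same argument computes $\operatorname{gr}_{\mathfrak m}Q_{a,a}$. So Steps 2 and 3 give
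$$J/pJ\cong\mathbb F_p[h_1,h_2]/(h_1^a,h_2^a),\qquad h_1=y+iv,\quad h_2=h_1-v.$$

Reversal preserves $C$, and moves the chosen sheet by a power of $q$. So it acts on $J$, sending the generator to plus or minus itself, compatibly with a substitution $v\mapsto-v$, $y\mapsto y+jv$. If $a=1$, its trace is $\pm1$.

If $a\ge2$, the only linear forms whose $a$-th powers lie in the span of $h_1^a$ and $h_2^a$ are the multiples of $h_1$ and of $h_2$. Since $\tau$ preserves the coefficient of $y$, it permutes $h_1$ and $h_2$. It changes the sign of their difference, so it exchanges them. In either case the trace of $\tau$ on $J$ is $\pm a$ modulo $p$, which is not zero.

But by Remark 2.2, $C$ has an $S^1$-cell decomposition whose cells are permuted freely by $\tau$. So the Lefschetz number of $\tau$ on $J\otimes\mathbb Q$ is zero. As $J$ lies in degrees of one parity, this is a contradiction. ∎

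It remains to choose $N$ and $p$.

**Theorem 7.5.** *A simply connected Besse manifold with $H^2(M;\mathbb Q)\neq0$ is Zoll. In particular, every Besse metric on $\mathbb CP^m$ is Zoll.*

*Proof.* The case of dimension two is [GG]. So let $m\ge2$, and suppose $M$ is not Zoll. The ratio $\kappa=k/N$ does not depend on $N$. We let $N\to\infty$. By the prime number theorem, for each $\eta>0$ there are primes $p$ with $p/N\to\eta$.

First we claim that
$$\limsup W/N\le\max(\kappa,1/t_1).\tag{7.2}$$
Otherwise, for arbitrarily large $N$ there is a prime $p$ with $\max(k,N/t_1,W/2)<p\le W$. Then some pair occurs, so $T\ne0$ by Lemma 7.3. This contradicts Lemma 7.2.

Suppose $\kappa<1/t_1$. Choose $\eta$ with
$$\max\bigl(\kappa,\ 1/t_2,\ 1/(2t_1)\bigr)<\eta<1/t_1,$$
and let $p/N\to\eta$. By (7.2), the three conditions of Proposition 7.4 hold for large $N$. This is impossible.

Suppose instead $\kappa\ge1/t_1$. The lengths $\beta_s-\alpha_s$ have average $k$, and by (7.2) the largest is $k+o(N)$. So they are all $k+o(N)$. Choose $\eta$ with
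$$\max(\kappa/2,\ 1/t_2)<\eta<\kappa,$$
and let $p/N\to\eta$. For large $N$ we have $W<2p$, the pair $(m+1,m+1)$ occurs, and $p$ divides $k!$ exactly once. By Lemma 7.3, $T$ contains $p\rho_{m+1,m+1}$. The residue of this function at $0$ is
$$\pm\binom{2m}{m}p^{-2m},$$
so it is not killed by $p^{2m-1}$. But $N/p<t_2$, so $p^{2m-1}T=0$ by Lemma 7.2 and (7.1). This is again a contradiction. ∎

By the Bott–Samelson theorem, the results of [GG] and [RW] for spheres, and Theorems 4.4 and 7.5, we have

**Corollary 7.6.** *Berger's conjecture holds for every manifold which does not have the cohomology ring of $\mathbb HP^m$, $m\ge2$, or of the Cayley plane. In particular it holds in dimensions at most $7$, and in all dimensions not divisible by $4$.*

## 8. Examples

These examples are not used in the proofs. They show that the configurations we had to exclude do occur in nearby settings.

**Example 8.1.** Perturb the Fubini–Study Hamiltonian by a small rational multiple of the momentum of a periodic Killing field. This gives a non-reversible Finsler metric on $\mathbb CP^m$ whose geodesics are all closed, of different lengths. These are Katok's examples [Zi]. The shortest geodesics form a product $\mathbb CP^{a-1}\times\mathbb CP^{b-1}$, where $a$ and $b$ are the multiplicities of the two extreme eigenvalues of the Killing field. This is the cohomology found in Step 2 of Proposition 7.4. Reversal is what rules it out, in Steps 3 and 4.

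**Example 8.2.** The link of the singularity $z_0^{2w}+z_1^2+z_2^2+z_3^2=0$, with $w\ge2$, is diffeomorphic to $S^3\times S^2$. It has a periodic Reeb flow, which complex conjugation reverses without fixing any orbit. The short orbits form the copy of $\mathbb RP^3$ given by $z_0=0$. This is the configuration left by Lemma 4.3, with $e=2$. Uebele [U1] distinguished these contact manifolds by symplectic homology with mod $2$ coefficients. The same $2$-torsion appears in the proof of Theorem 4.4, where the loop product prevents it from cancelling.

**Remark 8.3.** Sections 2 and 3 apply to every simply connected Besse manifold of dimension at least three. In the quaternionic and Cayley cases, however, the free loop space is simply connected. There is then no operator $q$, and we have no substitute for the difference equation of Lemma 6.2.
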